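\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\DD{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\GG{\mathcal{G}}
\def\BB{\mathcal{B}}
\def\PP{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title[Generic regularity and its failure]{On generic regularity and its failure in the nonlinear obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study monotone families of solutions to the obstacle problem for a convex, uniformly elliptic operator of class $C^{1,\alpha}$ in $\R^d$. We show that the singular set of almost every solution has dimension at most $d-4$, and that this bound is attained for every $d\ge5$. In our examples every solution in the family is singular. Hence Schaeffer's conjecture, in its formulation for monotone families, fails for convex operators in $\R^5$. In high dimensions it fails under any prescribed finite amount of smoothness.
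\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how large the singular set in the nonlinear obstacle problem can be for almost every member of a monotone family of solutions.

The \textit{classical obstacle problem} is the equation
\begin{equation}\label{eq1}
\triangle u=\chi_{\{u>0\}},\qquad u\ge0\quad\text{in }B_1\subset\R^d.
\end{equation}
By the work of Caffarelli \cite{C1,C2}, the free boundary $\partial\{u>0\}$ is a smooth hypersurface away from a closed set $\Sigma(u)$ of \textit{singular points}, where the blow-up of $u$ is a quadratic polynomial. This set may have dimension $d-1$. Schaeffer \cite{S} conjectured that it is generically empty.

The conjecture has mostly been studied in the following form. A \textit{monotone family} is a family of solutions $(u_t)_{t\in[0,1]}$, continuous on $\overline B_1\times[0,1]$ and nondecreasing in $t$, such that
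\begin{equation}\label{mono}
u_s-u_t\ge c_{t,K}(s-t)\quad\text{on }K,\qquad c_{t,K}>0,
\end{equation}
for all $s>t$ and all compact $K\subset\partial B_1\cap\{u_t>0\}$. The basic example is given by the boundary data $g+t$. The question is whether $\Sigma(u_t)=\emptyset$ for almost every $t$.

For \eqref{eq1}, Monneau \cite{M} answered this in the plane. Figalli, Ros-Oton and Serra \cite{FRS} proved that $\mathcal H^{d-4}(\Sigma(u_t))=0$ for almost every $t$, which settles $d\le4$. Franceschini and Zato\'n \cite{FZ} obtained expansions of all orders at most singular points. The recent preprints of Kim \cite{K} and Hu \cite{H} give a positive answer for $d=5$ and $d=6$. These works depend on monotonicity formulae for the Laplacian.

We consider the \textit{nonlinear obstacle problem}
\begin{equation}\label{eq2}
F(D^2u)=\chi_{\{u>0\}},\qquad u\ge0\quad\text{in }B_1,
\end{equation}
where $F$ is convex, uniformly elliptic and of class $C^{1,\alpha}$. The regular part of the free boundary was treated by Lee \cite{L}. Savin and Yu \cite{SY1,SY2} studied the singular set of a single solution by linearization. They recovered, up to an end-point exponent, the structure found by Figalli and Serra \cite{FS} for \eqref{eq1}.

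Our first result is that the generic codimension four holds in their whole class of operators. Throughout, $\dim$ is the Hausdorff dimension.

\begin{thm}\label{T1}
Let $d\ge2$, let $F$ satisfy \eqref{A1}--\eqref{A2}, and let $(u_t)$ be a monotone family of solutions to \eqref{eq2}. Then for almost every $t$,

a) $\Sigma(u_t)=\emptyset$ if $d\le3$;

b) $\dim\Sigma(u_t)\le d-4$ if $d\ge4$.
\end{thm}

Our second result shows that, unlike for the Laplacian, this cannot be improved. We write $C^\ell=C^{k,\beta}$ when $\ell=k+\beta$ with $k$ an integer and $\beta\in(0,1]$. In particular $\ell=2$ corresponds to $C^{1,1}$.

\begin{thm}[Failure of generic regularity]\label{T2}
Let $d\ge5$ and $2\le\ell<d-2$. There are an operator $F\in C^\ell$ satisfying \eqref{A1}--\eqref{A2}, a positive $g\in C^\infty(\partial B_1)$ and $t_0>0$ such that the solutions $u_t$ to \eqref{eq2} with boundary data $g+t$ satisfy
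$$\dim\Sigma(u_t)\ge d-2-\ell>0\qquad\text{for every }t\in[0,t_0].$$
One can take $\sup|DF-I|$ arbitrarily small.
\end{thm}

For $\ell=2$ the two theorems give $\dim\Sigma(u_t)=d-4$ for almost every $t$. In $\R^5$ the operator can be taken in $C^{2,\beta}$ for any $\beta<1$. The construction also applies to the Laplacian with a variable right-hand side.

\begin{thm}\label{T3}
Let $d\ge3$ and $0<\ell<d-2$. There is $f$, arbitrarily small in $C^\ell$, such that the conclusion of Theorem \ref{T2} holds for the equation $\triangle u=(1+f(x))\chi_{\{u>0\}}$.
\end{thm}

Thus a $C^{1,\alpha}$ right-hand side allows generic dimension $d-3-\alpha$, while a convex $C^{1,\alpha}$ operator allows only $d-4$. The gain comes from convexity. We approximate $u_t$ by functions $V$ whose Hessian is affine on each hyperplane parallel to the singular set. The error $F(D^2V)-1$ is then convex on these hyperplanes, so on average it has two derivatives. This replaces the higher order expansions of \cite{FRS}, which are not available here.

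Theorem \ref{T2} is in the spirit of Whitney's counterexample \cite{W} to the Morse--Sard theorem. The difficulty is that each singularity opens a hole in the contact set, which affects all later singularities in a nonlocal way. We compensate for all these effects at once by a fixed point argument.

Three questions are not settled here. For $d=4$ we obtain dimension zero, but not emptiness. Theorem \ref{T2} does not cover $C^\infty$ operators. It also concerns monotone families only, and does not produce an open set of boundary data with singular solutions.

The paper is organized as follows. Section 2 contains the hypotheses and the known results that we use. Section 3 deals with the linearized problem. We prove Theorem \ref{T1} in Section 4, and Theorems \ref{T2} and \ref{T3} in Section 5, which is independent of Section 4.

\section{Some known results}

\subsection{The operator}
We assume that $F$, defined on the space $\mathcal S_d$ of symmetric matrices, satisfies
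\begin{equation}\label{A1}
F(0)=0,\qquad F\text{ is convex},\qquad [DF]_{C^\alpha}\le C_F\ \text{ for some }\alpha\in(0,1),
\end{equation}
\begin{equation}\label{A2}
\Lambda^{-1}\|P\|\le F(M+P)-F(M)\le\Lambda\|P\|\quad\text{for all }P\ge0.
\end{equation}
A constant is \textit{universal} if it depends only on $d,\Lambda,\alpha,C_F$. We write $L_v=\sum F_{ik}(D^2v)\partial_{ik}$. By convexity,
\begin{equation}\label{conv}
L_v(w-v)\le F(D^2w)-F(D^2v).
\end{equation}
We denote the Pucci operators by $\mathcal M^\pm$, and use freely the Krylov--Safonov and Evans--Krylov theories, see \cite{CC}.

For a continuous function $a>0$, consider
\begin{equation}\label{eqa}
\min\{u,\ a(x)-F(D^2u)\}=0,
\end{equation}
which is \eqref{eq2} when $a=1$. This equation has a comparison principle. In a bounded convex domain it has a unique viscosity solution for any continuous nonnegative boundary data. By comparison, the solution depends continuously on $F$, $a$ and the data in the uniform norm. A convex combination of solutions is a supersolution, so for boundary data $g+t$,
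\begin{equation}\label{convt}
t\mapsto u_t(x)\quad\text{is convex for each }x.
\end{equation}

\subsection{The singular set}
The following is due to Lee \cite{L} and Savin--Yu \cite{SY1}; see also Section 2 and Theorem 5.1 a) in \cite{SY2}.

\begin{thm}\label{known}
Solutions to \eqref{eq2} satisfy interior $C^{1,1}$ estimates. At a free boundary point $\xi$, the rescalings $r^{-2}u(\xi+rx)$ converge as $r\to0$. The limit is either a half-space solution or a polynomial $p=\frac12x^TAx$ with $A\ge0$, $F(A)=1$. If $A$ has rank one, then $u(\xi+x)=p(x)+O(|x|^{2+\alpha_0})$ for some $\alpha_0>0$.
\end{thm}

The set $\Sigma(u)$ consists of the points where the limit is a polynomial. The \textit{top stratum} $\Sigma^{d-1}(u)$ is the subset where $A$ has rank one.

\section{The linearized problem}

Write $x=(x_1,x')$ and $H=\{x_1=0\}$. We denote by $B'_r$ the balls in $H$, and set $Q_r=(-r,r)\times B_r'$ and $Q_r(y)=y+Q_r$. Given an elliptic operator $L=\sum a_{ik}\partial_{ik}$ with constant coefficients and a continuous $f$, the \textit{thin obstacle problem} is
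\begin{equation}\label{thin}
Lw\le f,\qquad Lw=f\ \text{ in }\{x_1\ne0\}\cup\{w>0\},\qquad w\ge0\ \text{ on }H.
\end{equation}
By the maximum principle, a solution lies below any continuous $\overline w$ with $L\overline w\le f$ that is nonnegative on $H$ and dominates $w$ on the boundary.

\subsection{Compactness}
The next lemma is a variant of the linearization in \cite{SY1,SY2} which needs no gradient bound.

\begin{lem}\label{Lin}
Let $\Omega$ be a ball or a cylinder. Let $G_j(M,x)$ be continuous and uniformly elliptic, with $|G_j(0,x)|\le K$ and $G_j\to\sum a_{ik}M_{ik}-f(x)$ locally uniformly. Let $w_j\in C(\Omega)$ be uniformly bounded. Assume that, for some $\delta_j\to0$ and $h_j\to0$ in $C^2$,
\begin{enumerate}
\item $G_j(D^2w_j,x)\le0$ in $\Omega$, with equality in $\{w_j>\delta_j\}\cup\{|x_1|>\delta_j\}$;
\item $w_j\ge0$ on $\{x_1=h_j(x')\}$.
\end{enumerate}
Then a subsequence converges locally uniformly to a solution of \eqref{thin}.

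If $\Omega=B_1$, $w_j\in C(\overline B_1)$, and $w_j|_{\partial B_1}$ converges uniformly to a function that vanishes on $H$, then the convergence is uniform in $\overline B_1$.
\end{lem}

\begin{proof}
By H\"older estimates, a subsequence converges locally uniformly in $\Omega\setminus H$ to some $w$. Let $w_*\le w^*$ be its lower and upper relaxed limits. Since $\mathcal M^-(D^2w_j)\le K$, condition (2) and the exterior ball barrier give $w_*\ge-C|x_1|$ locally. By stability, $Lw_*\le f$, and $Lw^*\ge f$ where $w^*>0$. Hence $L(w^*)^+\ge-K$.

Let $y\in H\cap\Omega$, and let $A_\rho$ denote the average over the ellipsoid of size $\rho$ centered at $y$ which is associated to $L$. The mean value inequalities give
$$w^*(y)\le A_\rho(w^+)+C\rho^2\le A_\rho(w)+C\rho\le w_*(y)+C'\rho.$$
Thus $w^*=w_*$, and the first claim follows. For the second we use the usual barriers at a boundary point. The upper barrier is applied to $w_j$ if the point is not in $H$, and to the subsolution $\max\{w_j,\delta_j\}$ otherwise.
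\end{proof}

\subsection{Points of order greater than two}
In the rest of this section $f=0$. A linear change of variables preserving $H$ turns $L$ into $\triangle$. In these variables we split a solution near $H$ into its even and odd parts, $w=w^e+w^o$. Then $w^o$ is harmonic and $w^e$ solves \eqref{thin}. If $w^e\not\equiv0$, its Almgren frequency at $y\in H$ is monotone in the radius, and its limit is the degree of a homogeneous solution, see \cite{PSU}.

\begin{thm}[Franceschini--Savin \cite{FrS}]\label{gap}
There is no nonzero even solution to \eqref{thin}, with $L=\triangle$ and $f=0$, that is homogeneous of degree $\lambda\in(2,3)$.
\end{thm}

Let $\PP$ be the space of polynomials $P$ of degree at most $3$ with $LP=0$ and $P|_H=0$. They are odd. For $y\in H$ set
$$\DD(w,y,\rho)=\inf_{P\in\PP}\|w-P\|_{L^\infty(Q_\rho(y))}.$$
We say that $w$ has \textit{order greater than two} at $y$ if $\DD(w,y,\rho)=O(\rho^\nu)$ for some $\nu>2$. In that case $w^e=O(|x-y|^\nu)$. By Theorem \ref{gap}, either $w^e\equiv0$ or its frequency at $y$ is at least $3$. If $|y|\le\frac14$ and $\rho\le\frac18$, the monotonicity of the frequency and the Taylor expansion of $w^o$ give
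\begin{equation}\label{decay}
\DD(w,y,\rho)\le C\rho^3\|w\|_{L^\infty(Q_{3/4})},\quad\text{with $\rho^4$ in place of $\rho^3$ if }w^e\equiv0.
\end{equation}

As a first consequence, the anomalous part of the top stratum in \cite{SY2} is empty.

\begin{prop}\label{C21}
Let $u$ solve \eqref{eq2}, and let $0\in\Sigma^{d-1}(u)$ with blow-up $p$. Then $u-p=O(|x|^{3-\eps})$ for every $\eps>0$.
\end{prop}

\begin{proof}
We may assume that $p$ vanishes on $H$ and that $e(r)=\|u-p\|_{L^\infty(B_r)}>0$ for all $r$. Fix $\eps$ small and $2<\nu<\min\{2+\alpha_0,3-\eps\}$, and let $M(r)=\sup_{s\le r}s^{-\nu}e(s)$.

By Lemma \ref{Lin}, as $r\to0$ the functions $(u-p)(rx)/(r^\nu M(r))$ converge along subsequences to solutions of \eqref{thin} with $|w|\le|x|^\nu$. As above, $|w|\le C|x|^3$ near $0$, with $C$ universal. So for a small fixed $\theta$ and all small $r$ we have $e(\theta r)\le\theta^{3-\eps}r^\nu M(r)$. It follows that $M(\theta r)\le\theta^{3-\eps-\nu}M(r)$, and we iterate.
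\end{proof}

The next lemma is a form of the dimension reduction for ordered solutions introduced in \cite{FRS}; see also \cite{FR}.

\begin{lem}\label{Fed}
Let $\mathcal K\subset\overline{B'}_{1/4}\times C(Q_{3/4})$ be a compact set of pairs $(y,w)$, where $w$ solves \eqref{thin} and has order greater than two at $y$. Assume that any two of these functions are ordered. Then either $w^e\equiv0$ for all of them, or the set $Y$ of the points $y$ has dimension at most $d-2$.
\end{lem}

\begin{proof}
Assume $L=\triangle$. By Hopf's lemma, an even function which is harmonic outside $H$, has a sign, and is $o(|x-y|)$ at some $y\in H$, vanishes identically. So if one of the $w^e$ is zero, then all are. Suppose that none is. For the same reason $v_y:=w^e$ is determined by $y$, and therefore depends continuously on $y$.

Suppose $\dim Y>s>d-2$. The frequency $N(y,r)$ of $v_y$ at $y$ is continuous in $y$, and decreases to $\lambda(y)\ge3$ as $r\to0$. By Frostman's lemma and Egorov's theorem, the convergence is uniform on a compact set $Y_1\subset Y$ with $\mathcal H^s(Y_1)>0$. At a point $y_0\in Y_1$ of positive upper $\mathcal H^s_\infty$-density, some rescalings $\overline B_1\cap(Y_1-y_0)/r_j$ converge to a set $Y_\infty$ with $\mathcal H^s_\infty(Y_\infty)>0$. This set spans $H$.

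Let $e\in Y_\infty$ be the limit of $(y_j-y_0)/r_j$, with $y_j\in Y_1$. We normalize $v_{y_0}(y_0+r_jx)$ and $v_{y_j}(y_j+r_jx)$ in $L^2(\partial B_1)$. Along a subsequence they converge to nonzero solutions $q$ and $\tilde q$, where $q$ can be chosen independent of $e$. Both are homogeneous of degree $\lambda(y_0)$, by the uniform convergence on $Y_1$. By the ordering,
$$aq(x)-b\tilde q(x-e)$$
has a sign for some $a,b\ge0$ with $a+b=1$. Blowing down, $aq-b\tilde q$ has a sign, so it vanishes. Then $q(x)-q(x-e)$ has a sign. Blowing down again, so does $\partial_eq$. Since $\partial_eq$ has degree at least $2$, it vanishes. Hence $q$ depends only on $x_1$, which is impossible as $\lambda(y_0)\ge3$.
\end{proof}

\section{The generic dimension of the singular set}

In this section we prove Theorem \ref{T1}. Fix $\sigma\ge0$ with $\sigma>d-4$, and then $0<\eps<\alpha/8$ with $\sigma>d-4+5\eps$.

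We call a set $Z\subset B_1\times[0,1]$ \textit{negligible} if, for each $\delta>0$, it can be covered by sets $B_{r_i}(\xi_i)\times I_i$, with $I_i$ intervals, $r_i\le\delta$ and $\sum r_i^\sigma|I_i|\le\delta$. By Fatou's lemma, almost every $t$-slice of such a set has zero $\mathcal H^\sigma$ measure. For $\sigma=0$ this means that the slice is empty. It therefore suffices to cover the pairs $(\xi,t)$ with $\xi\in\Sigma(u_t)$ by countably many negligible sets.

\subsection{The increments and the lower strata}
As in \cite{FRS}, we begin with a lower bound for the increments of the family.

\begin{lem}\label{growth}
Let $\xi\in\Sigma(u_t)$. Set $a=1+\eps$ if $\xi\in\Sigma^{d-1}(u_t)$, and $a=\eps$ otherwise. Then for some $n\in\mathbb N$,
\begin{equation}\label{gr}
\sup_{B_r(\xi)}(u_s-u_t)\ge\tfrac1n\,r^a(s-t)\qquad\text{for all }s>t,\ r\le\tfrac1n.
\end{equation}
\end{lem}

\begin{proof}
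By \eqref{conv}, $v=(u_s-u_t)/(s-t)\ge0$ satisfies $L_{u_t}v\le0$ in $\{u_t>0\}$. By the maximum principle, each component of $\{u_t>0\}$ reaches a point of $\partial B_1$ where $u_t>0$. Then \eqref{mono}, a boundary barrier and the weak Harnack inequality bound $v$ from below on compact subsets of $\{u_t>0\}$, uniformly in $s$.

Choose affine coordinates in which $\xi=0$, the blow-up is $p=\frac12\sum a_ix_i^2$ with $a_1\ge a_2\ge\dots$, and $L_p=\triangle$. Let $\varrho=|x_1|$ in the first case and $\varrho=|(x_1,x_2)|$ in the second. Then $\triangle\varrho^a\ge\eps^2|x|^{a-2}$ where $\varrho>0$. For $c$ small, $\psi=\varrho^a-c|x|^a$ satisfies
$$\triangle\psi\ge\tfrac12\eps^2|x|^{a-2},\qquad|D^2\psi|\le C|x|^{a-2}\qquad\text{in the cone }\{\psi>0\}.$$
In the closure of this cone $p\ge c'|x|^2$. There $u_t>0$ for small $x\ne0$, and $D^2u_t\to D^2p$ as $x\to0$. Hence $L_{u_t}\psi\ge0$ in the cone near $0$, and the maximum principle gives $v\ge c''\psi$ there.
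\end{proof}

\begin{lem}\label{lower}
The pairs $(\xi,t)$ with $\xi\in\Sigma(u_t)\setminus\Sigma^{d-1}(u_t)$ form a countable union of negligible sets.
\end{lem}

\begin{proof}
For $n\in\mathbb N$ and a $2$-plane $\pi$, let $Z$ be the set of such pairs which satisfy $|\xi|\le1-\frac2n$, \eqref{gr}, and
$$u_t(\xi+x)>0\quad\text{if }0<|x|\le\tfrac1n\text{ and }\dist(x,\pi)\le\tfrac1n|x|.$$
The blow-ups have rank at least two, so countably many of these sets contain all the pairs.

Let $(\xi,t),(\bar\xi,\bar t)\in Z$ with $t\le\bar t$ and $|\xi-\bar\xi|\le r\le\frac1n$. Since $u_t(\bar\xi)\le u_{\bar t}(\bar\xi)=0$, we have $|\bar\xi-\xi|\le n\dist(\bar\xi-\xi,\pi)$. Thus the points $\xi$ can be covered by $Cr^{2-d}$ balls of diameter $r$. Moreover $u_{\bar t}\le Cr^2$ in $B_r(\xi)$, so $\bar t-t\le Cr^{2-\eps}$ by \eqref{gr}. The resulting cover has $\sum r_i^\sigma|I_i|\le Cr^{\sigma+4-d-\eps}\to0$.
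\end{proof}

\subsection{The top stratum}
Fix $n$. Let $Z$ be the set of pairs $z=(\xi,t)$ with $\xi\in\Sigma^{d-1}(u_t)$ and $|\xi|\le1-\frac2n$, which satisfy \eqref{gr} and
\begin{equation}\label{Zn}
|u_t(\xi+x)-p_z(x)|\le n|x|^{3-\eps}\quad\text{for }|x|\le\tfrac1n,
\end{equation}
where $p_z$ is the blow-up. This set is compact. By Proposition \ref{C21} and Lemma \ref{growth}, it remains to show that $Z$ is negligible. Constants may now depend on $n$ and $\eps$, unless they are called universal.

Orthonormal coordinates are \textit{adapted} to $z$ if $\xi=0$ and $p_z$ is a multiple of $x_1^2$. For a function $\psi$ on a cylinder $Q_r$ we write
$$[\psi](s)=\sup_{|x'|<r}|\psi(s,x')|.$$
Let $\mathcal A$ be the space of $C^{2,1}$ functions of the form $b_0(x_1)+x'\cdot b_1(x_1)$ that vanish on $H$ together with their gradient.

\begin{defi}
In coordinates adapted to $z=(\xi,t)\in Z$, let $\mathcal V(z,r)$ be the class of functions on $Q_r$ of the form
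$$V=p_z+x_1q+b,\qquad q\text{ a polynomial of degree}\le2,\quad b\in\mathcal A,\quad|D^3b|\le1.$$
With $f_V=F(D^2V)-1$, the \textit{error} of $V$ is
\begin{equation}\label{err}
\|u_t-V\|_{L^\infty(Q_r)}+r^{2-2\eps}\int_{-r}^r|s|^{\eps-1}[f_V](s)\,ds+r^{4-4\eps}.
\end{equation}
We denote by $E(z,r)$ the infimum of the errors over $\mathcal V(z,r)$.
\end{defi}

The quantity $E(z,r)$ is nondecreasing in $r$, and the choice $V=p_z$ gives $E(z,r)\le Cr^{3-\eps}$. The key property of the class is that $D^2V$ is affine in $x'$, so that
\begin{equation}\label{key}
f_V(s,\cdot)\text{ is convex for every }s.
\end{equation}

We say that $\bar z=(\bar\xi,\bar t)\in Z$ is a \textit{neighbor} of $(z,r)$ if $\bar t\ge t$ and $|\bar\xi-\xi|\le r/4$. A \textit{cell} is a triple $(S,z,r)$, where $S\subset Z$ is a compact set of neighbors of $(z,r)$. Its \textit{weight} is
$$r^\tau E(z,r),\qquad\tau:=\sigma-1-\eps>d-5+4\eps.$$

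We can now state the main lemma of this section. The use of a cover with variable radii, obtained by compactness, follows \cite{SY2}.

\begin{lem}\label{cover}
For $r$ small, every cell of radius $r$ is covered by finitely many cells of radii at most $r/8$, whose total weight is at most half of its weight.
\end{lem}

The proof relies on the following description of $E$ in terms of the linearized problem.

\begin{lem}\label{comp}
Let $z_j\in Z$, $r_j\to0$ and $E(z_j,r_j)\le E_j\le Cr_j^{3-\eps}$. Let $V_j\in\mathcal V(z_j,r_j)$ have error at most $2E_j$. We use coordinates adapted to $z_j$. Pass to a subsequence so that $L_{p_{z_j}}\to L$, and so that the convex functions
$$\Gamma_j(x')=\frac{r_j^{2-2\eps}}{E_j}\int_{-r_j}^{r_j}|s|^{\eps-1}f_{V_j}(s,r_jx')\,ds,\qquad|\Gamma_j|\le2,$$
converge locally uniformly in $B_1'$ to some $\Gamma$. Let $\bar z_j=(\bar\xi_j,\bar t_j)$ be neighbors of $(z_j,r_j)$, and
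$$w_j(x)=\frac1{E_j}(u_{\bar t_j}-V_j)(r_jx).$$
Then $|w_j|\le C_0$ in $Q_{3/4}$ for large $j$, with $C_0$ universal. Along a further subsequence, $\bar\xi_j/r_j\to y\in H$, and $w_j$ converges locally uniformly in $Q_{3/4}$ to a solution $w$ of \eqref{thin} with $f=0$. Along any such subsequence, for each $\rho\le\frac18$,
\begin{align}
\liminf\frac{E(\bar z_j,\rho r_j)}{E_j}&\ge\DD(w,y,\rho),\label{low}\\
\limsup\frac{E(\bar z_j,\rho r_j)}{E_j}&\le\DD(w,y,\rho)+C_0\rho^{5-d-2\eps}\,\triangle\Gamma(B'_{3\rho}(y))+\rho^{4-4\eps}.\label{up}
\end{align}
\end{lem}

Here $\triangle\Gamma$ is a nonnegative measure. Since $\Gamma$ has a universal Lipschitz bound in $B'_{3/4}$, we have $\triangle\Gamma(B'_{3\rho}(y))\le C\rho^{d-2}$. So the last two terms in \eqref{up} are at most $C\rho^{3-2\eps}$, with $C$ universal.

\begin{proof}[Proof of Theorem \ref{T1}]
The bound on $w_j$ in Lemma \ref{comp} shows that, for $r$ small, $u_{\bar t}-u_t\le CE(z,r)$ in $B_{r/2}(\xi)$ for every neighbor of $(z,r)$. By \eqref{gr}, a cell lies in a set $B_r(\xi)\times I$ with $|I|\le Cr^{-1-\eps}E(z,r)$. Thus $r^\sigma|I|$ is bounded by a constant times the weight.

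Cover $Z$ by finitely many compact subsets of small diameter. Each is a cell, based at one of its points with least $t$. Iterating Lemma \ref{cover} shows that $Z$ is negligible. Together with Lemma \ref{lower}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comp}]
We drop the index $j$. After moving a multiple of $x_1^2$ from $b$ to $x_1q$, we have $D^2b(0)=0$. Then \eqref{Zn} and the equivalence of norms on polynomials give
\begin{equation}\label{Vb}
|D^i(V-p_z)|\le Cr^{3-\eps-i}\quad\text{in }Q_r,\qquad0\le i\le3.
\end{equation}
In particular $V=0$ on $H$, and $V\ge cx_1^2-Cr^{2-\eps}|x_1|\ge-Cr^{4-2\eps}=-o(E)$. Also
\begin{equation}\label{L1}
r\int_{-r}^r[f_V]\,ds\le2r^\eps E=o(E).
\end{equation}

\smallskip
\textit{Step 1: Convergence.}
Let $\tilde u$ solve \eqref{eqa} in $Q_r$ with $a=F(D^2V)$ and boundary data $u_{\bar t}$. Let $\beta(x_1)$ satisfy $\beta''=\Lambda[f_V]$ and $\beta(0)=\beta'(0)=0$. By \eqref{A2}, the functions $u_{\bar t}\pm(\sup\beta-\beta)$ are a supersolution and a subsolution of this problem. Hence $\tilde u-u_{\bar t}=o(E)$ by \eqref{L1}.

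Let $\tilde w=(\tilde u-V)(rx)/E$. Since $u_{\bar t}\ge u_t$, we have $\tilde w\ge-3$. The function $\tilde w$ satisfies conditions (1) and (2) of Lemma \ref{Lin}, with $h_j=0$ and
$$G(M,x)=\frac{r^2}E\Big(F\big(D^2V(rx)+\tfrac E{r^2}M\big)-F\big(D^2V(rx)\big)\Big).$$
Moreover $\tilde w(\bar\xi/r)\le1$, since $u_{\bar t}(\bar\xi)=0$. The weak Harnack inequality for $\tilde w+3$ and the local maximum principle for $\max\{\tilde w,1\}$ give a universal bound in $Q_{3/4}$. Lemma \ref{Lin} gives the convergence.

\smallskip
\textit{Step 2: Change of center.}
Write $p_z=\frac12l^2$ and $\bar p:=p_{\bar z}(\cdot-\bar\xi)=\frac12\bar l^2$, with $l,\bar l$ affine. By Step 1, \eqref{Zn} and \eqref{Vb}, we have $|l^2-\bar l^2|\le Cr^{3-\eps}$ in $Q_{r/2}$. For a suitable sign of $\bar l$, it follows that $|l-\bar l|\le Cr^{2-\eps}$ in $Q_r$. In particular $y\in H$.

We can therefore choose coordinates adapted to $\bar z$ so that the point with new coordinates $x$ has old coordinates $(x_1,\bar\xi'+x')+e(x)$, where $e$ is affine and $|e|\le Cr^{2-\eps}$ in $Q_r$. From now on we work in the new coordinates, on $Q_{\rho r}$, and allow error terms to depend on $\rho$. Let $W$ be $V-p_z$ written in the old coordinates, and set
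$$\hat V=\bar p+\bar l\,(l-\bar l)+W(x_1,\bar\xi'+x').$$
Then $\hat V-\bar p$ has the form $x_1q+b$ with $\deg q\le2$, $b\in\mathcal A$, and it satisfies the bounds \eqref{Vb}. These bounds also give $|\hat V-V|+r^2|D^2\hat V-D^2V|\le Cr^{4-2\eps}$ and, with $f_V$ written in the old coordinates,
\begin{equation}\label{fhat}
f_{\hat V}(x)=f_V(x_1,\bar\xi'+x')+O(r^{2-2\eps}).
\end{equation}
Let $\bar L=L_{\bar p}$, and note that $\bar L\to L$. If $D^2V_1$ and $D^2V_2$ are within $Cr^{1-\eps}$ of $D^2\bar p$, then
\begin{equation}\label{tay}
|f_{V_1}-f_{V_2}-\bar L(V_1-V_2)|\le Cr^{\alpha/2}|D^2(V_1-V_2)|.
\end{equation}

\smallskip
\textit{Step 3: A Cauchy problem.}
Let $\psi$ be Lipschitz and affine in $x'$. If $\bar a_{ik}$ are the coefficients of $\bar L$, then
$$\bar L(b_0+x'\cdot b_1)=\bar a_{11}(b_0''+x'\cdot b_1'')+2\sum_{i>1}\bar a_{1i}(b_1')_i.$$
So there is a unique $R\psi\in\mathcal A$ with $\bar LR\psi=\psi$. With $\|\psi\|_1=\frac1r\int[\psi]\,ds$, direct integration gives
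\begin{equation}\label{R}
\begin{gathered}
|R\psi|\le Cr^2\|\psi\|_1,\qquad[D^2R\psi]\le C([\psi]+\|\psi\|_1),\\
|D^3R\psi|\le C\sup\big(|\nabla\psi|+|\psi|/r\big).
\end{gathered}
\end{equation}
If $v=x_1q+b$ as above, then $\bar Lv$ is affine in $x'$ and $R\bar Lb=b$. Hence $v-R\bar Lv$ is a polynomial of degree at most $3$, which vanishes on $H$ and is annihilated by $\bar L$.

\smallskip
\textit{Step 4: Proof of \eqref{low}.}
We may assume $E(\bar z,\rho r)\le CE$. Let $V'\in\mathcal V(\bar z,\rho r)$ have error $E(\bar z,\rho r)+o(E)$. Then $v=V'-\hat V=O(E)$. Write $v=P+R\psi$ with $\psi=\bar Lv$. The estimates \eqref{Vb} and \eqref{L1} hold for $V'$ as well. So \eqref{fhat}, \eqref{tay} and \eqref{R} give
$$r^2\|\psi\|_1\le o(E)+o(1)\big(r^2\|\psi\|_1+\sup|P|\big).$$
Therefore $R\psi=o(E+\sup|P|)$, and then $P=O(E)$ and $R\psi=o(E)$. After rescaling by $r$, the functions $(V'-V)/E$ converge along a subsequence to an element of $\PP$. This proves \eqref{low}.

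\smallskip
\textit{Step 5: Proof of \eqref{up}.}
Given $P\in\PP$, let $\tilde P(x)=EP(y+x/r)$. The function $\bar L\tilde P$ is affine and of size $o(E/r^2)$. Let $\Pi$ be the $L^2(B'_{\rho r})$ projection onto affine functions of $x'$, applied for each $x_1$. Its norm on $L^\infty$ depends only on $d$. Set
$$\tilde V=\hat V+\tilde P,\qquad V'=\tilde V-R\,\Pi f_{\tilde V}.$$

We first check that $V'\in\mathcal V(\bar z,\rho r)$. Let $v=\tilde V-\bar p$ and $\Phi=f_{\tilde V}-\bar Lv$. Then $|\Phi|+r|\nabla\Phi|\le Cr^{1-\eps+\alpha/2}$, and
$$V'=\bar p+(v-R\bar Lv)-R\,\Pi\Phi.$$
By \eqref{R}, $|D^3R\,\Pi\Phi|\le Cr^{\alpha/2-\eps}\le1$, as required.

Next, $\|f_{\tilde V}\|_1=o(E/r^2)$, so $V'=V+\tilde P+o(E)$. The first term in the error of $V'$, divided by $E$, therefore tends to $\|w-P\|_{L^\infty(Q_\rho(y))}$.

For the second term, let $\omega(s)$ be the distance in $L^\infty(B'_{\rho r}(\bar\xi'))$ from $f_V(s,\cdot)$ to the affine functions. By \eqref{fhat}, \eqref{tay} and \eqref{R},
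$$[f_{V'}](s)\le C_d\,\omega(s)+Cr^{2-2\eps}+Cr^{\alpha/2}\big([f_V](s)+E/r^2\big).$$
The last two terms contribute $O(r^{4-3\eps}+r^{\alpha/2-\eps}E)=o(E)$ to \eqref{err}.

Finally, a convex function $g$ on $B'_{2\rho}$ satisfies
$$\inf_{a\text{ affine}}\|g-a\|_{L^\infty(B'_\rho)}\le C_d\,\rho^{1-d}\inf_{a\text{ affine}}\|g-a\|_{L^1(B'_{2\rho})}\le C_d'\,\rho^{3-d}\,\triangle g(B'_{2\rho}),$$
by the Poincar\'e inequality and $|D^2g|\le\triangle g$. By \eqref{key} this applies to $g=f_V(s,r\,\cdot)$. Integrating in $s$, we get
$$\frac{(\rho r)^{2-2\eps}}E\int_{-\rho r}^{\rho r}|s|^{\eps-1}\omega(s)\,ds\le C_d'\,\rho^{5-d-2\eps}\,\triangle\Gamma_j\big(B'_{2\rho}(\bar\xi'/r)\big),$$
and \eqref{up} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
\textit{Step 1: In Lemma \ref{comp}, $w$ has order greater than two at $y$.}

Let $M(z,r)=\sup_{s\le r}s^{-5/2}E(z,s)$. Apply Lemma \ref{comp} with $\bar z_j=z_j$ and $E_j=r_j^{5/2}M(z_j,r_j)$. By \eqref{low}, the limit satisfies $\DD(w,0,\rho)\le\rho^{5/2}$. By \eqref{decay}, the right-hand side of \eqref{up} is then at most $C\rho^{3-2\eps}$ with $C$ universal. Hence there is $\theta$ such that, for all small $r$ and all $z\in Z$,
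$$E(z,\theta r)\le\tfrac12(\theta r)^{5/2}M(z,r).$$
This gives $M(z,\theta r)\le\frac12M(z,r)$. So the supremum defining $M(z,r)$ can be restricted to $s\in[\theta r,r]$, and
$$E(z,s)\le C(s/r)^{5/2}E(z,r)\qquad\text{for }s\le r.$$
In the general situation of Lemma \ref{comp}, we apply this at $\bar z_j$ with radius $r_j/8$. By \eqref{up}, $E(\bar z_j,r_j/8)\le CE_j$. Then \eqref{low} gives $\DD(w,y,\rho)\le C\rho^{5/2}$.

\smallskip
\textit{Step 2: The cover.}
Suppose that the lemma fails for cells $(S_j,z_j,r_j)$ with $r_j\to0$. We use Lemma \ref{comp} with $E_j=E(z_j,r_j)$. Each $\bar z\in S_j$ gives a pair $(\bar\xi/r_j,w_j)$, and any sequence of such pairs with $j\to\infty$ has a convergent subsequence. After passing to a subsequence, these sets of pairs converge to a compact set $\mathcal K$. By Step 1 and the monotonicity of the family, Lemma \ref{Fed} applies to $\mathcal K$.

Fix $\rho_0$ small. Using dyadic cubes in $H$, cover $Y$ by finitely many balls $B_{\rho_i/8}(y_i)$ that meet $Y$. Here $y_i\in H$, the $\rho_i\le\rho_0$ are powers of $2$, and the centers of balls of equal radius are $c\rho_i$-separated. If $\dim Y\le d-2$ we also require $\sum\rho_i^{\tau+3}\le\rho_0$, which is possible since $\tau+3>d-2$.

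For large $j$ these balls contain $\bar\xi/r_j$ for every $\bar z\in S_j$. Let $S_{j,i}$ be the set of $\bar z\in S_j$ with $\bar\xi/r_j\in\overline B_{\rho_i/8}(y_i)$. Discard the empty sets, and let $z_{j,i}\in S_{j,i}$ have the least parameter. The cells $(S_{j,i},z_{j,i},\rho_ir_j)$ cover $S_j$.

We apply \eqref{up} to each $z_{j,i}$ along a subsequence, and bound $\DD$ by \eqref{decay}. For each dyadic $\rho$ there are at most $C\rho^{1-d}$ indices with $\rho_i=\rho$, and the corresponding balls $B'_{4\rho}(y_i)$ have bounded overlap. In both alternatives of Lemma \ref{Fed} we obtain
$$\limsup_j\sum_i\rho_i^\tau\,\frac{E(z_{j,i},\rho_ir_j)}{E_j}\le C\rho_0+C\sum_{\rho\le\rho_0\text{ dyadic}}\rho^{\tau+5-d-4\eps}.$$
The exponent is positive, so the right-hand side is less than $\frac12$ for small $\rho_0$. This is a contradiction.
\end{proof}

\section{Families that are singular for every parameter}

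In this section we prove Theorems \ref{T2} and \ref{T3}. We set
$$\kappa=\ell+1<d-1,\qquad m=\lceil\ell\rceil,\qquad\eps_1=\frac1{8d}.$$

We start from a solution $U$ that vanishes exactly on a sphere. If $u_t-U\approx-r^\kappa|x_1|$ in a ball of radius $r$, with $x_1$ the normal variable, then the contact set there is a layer of thickness about $r^\kappa$. We add a forcing term that reduces the thickness to $(\theta r)^\kappa$ in the middle of the ball, for $t$ in a certain interval. The middle region contains about $\theta^{1-d}$ balls of radius $\theta r$, and we repeat the construction in each of them on a subinterval. Only about $\theta^{-\kappa}$ subintervals are needed. Since $\kappa<d-1$, each subinterval can be given many balls.

\subsection{One step in the linearized problem}
For a continuous function $v$ that is $C^1$ up to $H$ from both sides, let
$$\NN v=\tfrac12\big(\partial_1v(0^+,x')-\partial_1v(0^-,x')\big).$$
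The part of $\triangle v$ carried by $H$ is $2\NN v\,\mathcal H^{d-1}$. Define
$$\GG=\{g\in C(\partial B_1):\ -3|x_1|\le g\le-|x_1|\}.$$
For $g\in\GG$, let $w_g$ be harmonic in $B_1\setminus H$, equal to $g$ on $\partial B_1$ and to $0$ on $H$. Then $-3|x_1|\le w_g\le-|x_1|$, so $\NN w_g\le-1$.

Let $\eta$ be small. Let $\BB$ be the set of continuous functions $b$ on $\R^d$ such that:
\begin{enumerate}
\item $b$ is supported in $\overline B_{3\eta}$, vanishes on $H$, and $|\nabla b|\le C_1$;
\item $\|b\|_{C^{m+2,1}}\le C_\eta$ in each closed half-space;
\item the function $f_b$, defined as $\triangle b$ outside $H$, vanishes in $B_\eta$, and its derivatives of orders $0,\dots,m$ tend to zero at $H$.
\end{enumerate}
This set is convex and compact in the uniform norm. The functions $f_b$ are bounded in $C^{m,1}(\R^d)$, and $b\mapsto f_b$ is continuous in the uniform norm.

\begin{lem}\label{bump}
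There are $C_1=C_1(d,m)$ and $C_\eta$ with the following property. If $2\theta^\kappa\le1$, there is a continuous map $\GG\ni g\mapsto b=b[g,\theta]\in\BB$ such that
$$w_g+b=-2\theta^\kappa|x_1|\ \text{ in }B_\eta,\qquad\NN(w_g+b)\le-2\theta^\kappa\ \text{ on }B_1'.$$
\end{lem}

\begin{proof}
We work in each half-ball separately. There $v=-2\theta^\kappa|x_1|-w_g$ is harmonic and vanishes on $H$, so all its derivatives are bounded in $B_{1/2}$. Let $\psi=\partial_1v(0,\cdot)$ and
$$\mathcal T\psi=\sum_{i=0}^m\frac{(-1)^i}{(2i+1)!}\,x_1^{2i+1}\triangle^i\psi.$$
Let $\chi_1(x_1)$ and $\chi_2(x')$ be standard cut-offs with values in $[0,1]$, equal to $1$ up to distance $\eta$ from the origin and to $0$ beyond $2\eta$. Set
$$b=\chi_1\big(\mathcal T(\chi_2\psi)+\chi_2(v-\mathcal T\psi)\big).$$
Then $b=v$ in $B_\eta$. Since $v-\mathcal T\psi=O(|x_1|^{2m+3})$, we have $\triangle b=O(|x_1|^{2m+1})$. The gradient bound does not depend on $\eta$, because $|x_1|\le2\eta$ on the support. Finally, $\NN(w_g+b)=(1-\chi_2)\NN w_g-2\chi_2\theta^\kappa$.
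\end{proof}

The next lemma says that the class $\GG$ reproduces itself in the small balls, whatever corrections are made inside them later.

\begin{lem}\label{flat}
There is $\eta=\eta(d,m)>0$ such that the following holds for $\theta\le\eta/20$. Let $g\in\GG$, and let $y_J\in B'_{\eta/2}$ be $10\theta$-separated points. Let $\beta_J$ be continuous functions, $C^1$ in each closed half-space, supported in $\overline B_{3\eta}$ and vanishing on $H$, with $|\nabla\beta_J|\le2C_1$. Set
$$W=w_g+b[g,\theta]+\sum_J\theta^{\kappa+1}\beta_J\Big(\frac{x-y_J}\theta\Big),$$
and assume that $\triangle W=f$ in $B_1\setminus H$ with $f$ continuous in $B_1$. Let $w\in C(\overline B_1)$ solve \eqref{thin} with $L=\triangle$, and assume
$$|w-g|\le\eps_1\theta^\kappa\quad\text{on }\partial B_1.$$
Then $w_J(x)=\theta^{-\kappa-1}w(y_J+\theta x)$ satisfies $w_J|_{\partial B_1}\in\GG$ and $|w_J|\le7$ in $\overline B_2$.
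\end{lem}

\begin{proof}
Let $\chi$ be a radial cut-off, equal to $1$ in $B_{1/2}$ and supported in $B_1$, and let
$$h=A\,\eta^{d-1}\chi(x)\,\big|(|x_1|+\eta,\,x')\big|^{2-d}.$$
Then $0\le h\le A\eta$, $\NN h\le0$, and $|\triangle h|\le CA\eta^{d-1}$ outside $H$. We fix $A=A(d,C_1)$ so that $\NN h\le-2C_1$ on $B'_{3\eta}$. We then fix $\eta$ so that $|\triangle h|\le\eps_1/3$ outside $H$ and $h+|\beta_J|\le1$. The function
$$\Theta=\theta^{\kappa+1}\Big(\sum_Jh\Big(\frac{x-y_J}\theta\Big)-\eps_1\big(\sqrt{1+x_1^2/\theta^2}-1\big)\Big)$$
is superharmonic outside $H$, nonnegative on $H$, and at least $-\eps_1\theta^\kappa$ in $\overline B_1$. By Lemma \ref{bump}, $\NN(W+\Theta)\le-2\theta^\kappa$ on $B_1'$.

For $y\in B'_{1/2}$ let
$$Z_y=4\big(|x-y|^2-dx_1^2+d|x_1|\big).$$
It is harmonic outside $H$, nonnegative on $H$, at least $1$ on $\partial B_1$, and $\NN Z_y=4d$. Therefore
$$W-\eps_1\theta^\kappa Z_y\le w\le W+\Theta+2\eps_1\theta^\kappa Z_y\quad\text{in }B_1.$$
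The first inequality is the maximum principle in each half-ball, and the second is the comparison principle for \eqref{thin}.

Choose $y=(0,x')$, so that $Z_y(x)\le4d|x_1|$. Since $\overline B_{2\theta}(y_J)\subset B_\eta$, we obtain
$$-3|x_1|+\beta_J\le w_J\le-|x_1|+\beta_J+h\quad\text{in }\overline B_2.$$
Both $\beta_J$ and $h$ vanish on $\partial B_1$, and the lemma follows.
\end{proof}

\subsection{The operator}
Fix $c\in(0,\frac12]$ and let
$$F_0(M)=\tr M+c\big(\sqrt{1+|M|^2}-1\big),\qquad|M|^2=\tr M^2.$$
This operator is smooth, uniformly elliptic, rotation invariant, and uniformly convex on bounded sets. Solving an ODE, we find a smooth radial $U$ near the unit sphere $\mathbb S$ with
$$F_0(D^2U)=1,\qquad U=|\nabla U|=0\ \text{ on }\mathbb S.$$
For $\nu\in\mathbb S$ we have $D^2U(\nu)=\gamma\,\nu\otimes\nu$ with $\gamma>0$. Hence $U$ is comparable to $\dist(\cdot,\mathbb S)^2$.

We use the Hessian to record the position. Defining an operator on the Hessian image of a given function is a familiar device, see for instance \cite{NV}. At $e_1$ we have
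$$\partial_iD^2U=\gamma(e_1\otimes e_i+e_i\otimes e_1)\quad(i>1),$$
while $\partial_1D^2U$ is diagonal with $\partial_1U_{22}=\gamma$. So $x\mapsto D^2U(x)$ is an immersion at $e_1$. There is then a smooth map $\Psi:\mathcal S_d\to\R^d$ with $\Psi(D^2U(x))=x$ near $e_1$. Fix $\zeta\in C_c^\infty(\mathcal S_d\setminus\{0\})$ equal to $1$ near $D^2U(e_1)$. Our operator will have the form
\begin{equation}\label{Fdef}
F=F_0-\zeta\cdot(f\circ\Psi),\qquad\text{so that}\quad F(D^2U)=1-f\ \text{ near }e_1.
\end{equation}

The function $f$ is built on a tree. Given a small $r_0$ and a sequence with $\theta_{j+1}\in\{\theta_j,\theta_j/2\}$, set
$$r_{j+1}=\theta_jr_j,\qquad N_j=\big\lceil128\,\eps_1^{-1}(2/\theta_j)^\kappa\big\rceil,\qquad m_j=\lfloor c_1\theta_j^{\kappa+1-d}\rfloor,$$
$$\delta_0=r_0^{\kappa+2},\qquad\delta_{j+1}=\delta_j/N_j.$$
Here $c_1$ is so small that $B'_{\eta/2}$ contains $N_jm_j$ points that are $10\theta_j$-separated. Since $\kappa<d-1$, we can fix $\theta_0\le\eta/20$ so that all $m_j\ge1$.

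A node $I$ of generation $j$ has a center $x_I\in\mathbb S$, a parameter $t_I$, and a chart
$$T_I(x)=x_I+r_jO_Ix,\qquad O_I=\big(DF_0(\gamma\,x_I\otimes x_I)\big)^{1/2}R_I,$$
where $R_I$ is orthogonal and $R_Ie_1=x_I$. The map $O_I$ sends $H$ isometrically onto $x_I^\perp$, and stretches the normal direction by a fixed factor in $[1,\sqrt{3/2}]$. In this chart the linearization of $F_0$ at $D^2U(x_I)$ is the Laplacian.

The root $I_0$ has center $e_1$ and parameter $2\delta_0$. A node $I$ of generation $j$ has $N_jm_j$ children $J$. They correspond to $10\theta_j$-separated points $y_J\in B'_{\eta/2}$, and $x_J$ is the radial projection of $T_I(y_J)$ onto $\mathbb S$. We divide $[t_I-\delta_j,t_I+\delta_j]$ into $N_j$ equal intervals, and assign the midpoint of each as the parameter of $m_j$ children. If $r_0$ is below a fixed constant, the sets $T_J(\overline B_2)$ are pairwise disjoint and contained in $T_I(B_\eta)$.

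Given any choice of $b_I\in\BB$, one for each node, define
\begin{equation}\label{fdef}
f=\eps_0\sum_j\ \sum_{I\text{ of generation }j}r_j^\ell\;f_{b_I}\circ T_I^{-1}.
\end{equation}
The terms have disjoint supports and are uniformly bounded in $C^\ell$. At most two of them enter any difference quotient, so $\|f\|_{C^\ell}\le C\eps_0$. Since $\ell\ge2$, we can fix $\eps_0$ so small that $F$ in \eqref{Fdef} satisfies \eqref{A1}--\eqref{A2}. Note that only $I$ and its descendants contribute to $f$ in $T_I(B_2)$.

Let $\Omega=T_{I_0}(B_1)$. On $\partial\Omega$ choose a smooth $g_0\ge0$ within $\delta_0$ of
$$\big(U-2\eps_0r_0^{\kappa+1}|x_1|\circ T_{I_0}^{-1}\big)^+.$$
For $t\in[0,4\delta_0]$ let $u_t$ solve $F(D^2u)=\chi_{\{u>0\}}$, $u\ge0$, in $\Omega$ with data $g_0+t$. For $I$ of generation $j$ set
$$w^I_t=\frac{(u_t-U)\circ T_I}{\eps_0\,r_j^{\kappa+1}},\qquad g_I=\max\big\{-3|x_1|,\ \min\{w^I_{t_I},-|x_1|\}\big\}\Big|_{\partial B_1}.$$
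Thus $g_I$ is a closest element of $\GG$ to $w^I_{t_I}|_{\partial B_1}$. By the choice of $g_0$,
\begin{equation}\label{root}
w_t^{I_0}\to-2|x_1|\quad\text{uniformly on $\partial B_1$ and in $t$, as }r_0\to0.
\end{equation}

The map $(b_I)\mapsto(b[g_I,\theta_j])$ sends the compact convex set $\prod_I\BB$ into itself. It is continuous in the product topology, since $f$, $F$ and $u_t$ vary continuously in the uniform norm. By the Schauder--Tychonoff theorem, we can choose the $b_I$ so that
\begin{equation}\label{fix}
b_I=b[g_I,\theta_j]\quad\text{for every $j$ and every node $I$ of generation $j$.}
\end{equation}

\subsection{The iteration}
We call a node $I\ne I_0$ of generation $j$ \textit{good} if, whenever $|t-t_I|\le2\delta_j$,
$$|w_t^I|\le8\ \text{ in }B_2,\qquad|w^I_t-g_I|\le\eps_1\theta_j^\kappa\ \text{ on }\partial B_1.$$
The root is good by convention.

\begin{lem}\label{iter}
For each $\theta\in\{2^{-i}\theta_0\}$ there is $\bar r(\theta)>0$, independent of $r_0$, of the sequence $(\theta_i)$ and of all other choices in the tree, such that the following holds. Assume \eqref{fix}. If $I$ is a good node of generation $j$ and $r_j\le\bar r(\theta_j)$, then its children are good.
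\end{lem}

\begin{proof}
\textit{Step 1: For each child $J$ and for $|t-t_I|\le2\delta_j$, we have}
\begin{equation}\label{st1}
|w^J_t|\le8\ \text{ in }B_2,\qquad\dist\big(w_t^J|_{\partial B_1},\GG\big)\le\tfrac12\eps_1(\theta_j/2)^\kappa.
\end{equation}

Suppose that this fails along a sequence of constructions, nodes and parameters, with $\theta_j=\theta$ fixed and $r=r_j\to0$. By a diagonal argument we may assume that the tree below $I$ stabilizes, generation by generation. We may also assume that $b_K$ converges for $K=I$ and for each descendant $K$, and that
$$T_I^{-1}T_K(x)\to y_K+\rho_KS_Kx,$$
where $y_K\in H$, $\rho_K>0$, and $S_K$ is orthogonal with $S_Ke_1=e_1$. We keep the notation $b_K$ for the limits.

By \eqref{fdef}, $f\circ T_I/(\eps_0r^\ell)$ converges uniformly in $B_2$ to a continuous function $f_\infty$. Outside $H$, this is the Laplacian of
$$b_I+\sum_{K\text{ descendant}}\rho_K^{\kappa+1}\,b_K\Big(\frac{S_K^{-1}(x-y_K)}{\rho_K}\Big)=b_I+\sum_{J\text{ child}}\theta^{\kappa+1}\beta_J\Big(\frac{x-y_J}\theta\Big).$$
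Here $\beta_J$ collects the terms of $J$ and of its descendants. The terms of a given generation have disjoint supports. So the series converges in $C^1$ on each closed half-space, and $|\nabla\beta_J|\le C_1\sum_{i\ge0}\theta_0^{i\kappa}\le2C_1$. Thus the $\beta_J$ are as in Lemma \ref{flat}.

The functions $w^I_t$ satisfy conditions (1) and (2) of Lemma \ref{Lin}, with the graph given by $T_I^{-1}(\mathbb S)$ and
$$G(M,x)=\frac{F\big(D^2U(T_Ix)+\eps_0r^\ell O_I^{-T}MO_I^{-1}\big)-1}{\eps_0r^\ell}.$$
Indeed, $u_t\circ T_I>0$ where $w_t^I>0$. For bounded $w_t^I$ this also holds outside a vanishing neighborhood of $H$, because $\kappa+1>2$. The function $\nabla f$ is Lipschitz and is $O(r^{\ell-1})$ in $T_I(B_2)$. Therefore $G\to\tr M-f_\infty(x)$, by \eqref{Fdef}.

If $I\ne I_0$, then $w_t^I$ and $w^I_{t_I}$ are bounded in $B_2$, since $I$ is good. If $I=I_0$, they are bounded in $B_1$ by \eqref{root} and the maximum principle, and the last part of Lemma \ref{Lin} applies. In both cases, along a subsequence, $g_I\to g\in\GG$ and $w^I_t\to w$ uniformly in $\overline B_1$. The limit solves \eqref{thin} with right-hand side $f_\infty$, and $|w-g|\le\eps_1\theta^\kappa$ on $\partial B_1$. By \eqref{fix}, the limit of $b_I$ is $b[g,\theta]$.

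So Lemma \ref{flat} applies. Since $w_t^J\to w_J\circ S_J$ uniformly in $\overline B_2$, we find that \eqref{st1} eventually holds, a contradiction.

\smallskip
\textit{Step 2: Restriction to the shorter interval.}
By \eqref{convt} and \eqref{st1}, for $x\in B_2$ the function $t\mapsto w_t^J(x)$ is convex and bounded by $8$ on $|t-t_I|\le2\delta_j$. Its Lipschitz constant on $|t-t_I|\le\frac32\delta_j$ is therefore at most $32/\delta_j$. This range contains the interval $|t-t_J|\le2\delta_{j+1}$, on which
$$|w^J_t-w^J_{t_J}|\le64/N_j\le\tfrac12\eps_1(\theta_j/2)^\kappa.$$
We combine this with \eqref{st1} at $t=t_J$. Since $\theta_{j+1}\ge\theta_j/2$, the node $J$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $r_0\le\bar r(\theta_0)$. Set $\theta_{j+1}=\theta_j/2$ if $r_{j+1}\le\bar r(\theta_j/2)$, and $\theta_{j+1}=\theta_j$ otherwise. Then $r_j\le\bar r(\theta_j)$ for all $j$, and $\theta_j\to0$. Choose the $b_I$ as in \eqref{fix}. By Lemma \ref{iter}, all nodes are good.

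Fix $t\in[\delta_0,3\delta_0]$. We select a subtree, starting from the root. For each selected node of generation $j$, we select $m_j$ children with $|t-t_J|\le\delta_{j+1}$. Let
$$K_t=\bigcap_j\ \bigcup_{I\text{ selected, of generation }j}T_I(\overline B_1)\ \subset\ \mathbb S\cap\Omega.$$
If $\xi\in K_t$, then for $j\ge1$ the ball $B_{r_j}(\xi)$ lies in $T_I(B_2)$ for a selected $I$. Hence
$$|u_t-U|\le8\eps_0r_j^{\ell+2}\quad\text{in }B_{r_j}(\xi).$$
So $\xi$ is a free boundary point, and the blow-up along $r_j$ is $\frac\gamma2(x\cdot\xi)^2$. This shows that $K_t\subset\Sigma^{d-1}(u_t)$.

Consider the probability measure on $K_t$ which gives equal mass to the selected nodes of each generation. A ball of radius $\rho\in[r_{j+1},r_j]$ meets a bounded number of the sets of generation $j$. Its mass is thus at most
$$C\prod_{i<j}m_i^{-1}\le C^{j+1}r_j^{d-1-\kappa}.$$
Since $\theta_j\to0$ and $\theta_{j+1}\ge\theta_j/2$, we have $C^j=r_j^{-o(1)}$ and $r_{j+1}=r_j^{1+o(1)}$. So the mass is at most $\rho^{d-1-\kappa-o(1)}$, and
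$$\dim K_t\ge d-1-\kappa=d-2-\ell.$$

Finally, $r_0^{-2}u_t\circ T_{I_0}$ solves \eqref{eq2} in $B_1$ for the operator $M\mapsto F(O_{I_0}^{-T}MO_{I_0}^{-1})$. After a translation and a dilation of the parameter, the boundary data are $g+t$ with $g>0$ smooth and $t\in[0,t_0]$. The derivative of this operator is as close to the identity as we wish, if $c$ and then $\eps_0$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $c=0$, so that $F_0$ is the trace and the $O_I$ are orthogonal. Define $f$ by \eqref{fdef}, and replace the equation for $u_t$ by $\triangle u=(1+f(x))\chi_{\{u>0\}}$. In Step 1 of Lemma \ref{iter} we now have
$$G(M,x)=\tr M-\frac{f(T_Ix)}{\eps_0r^\ell}.$$
The condition $\ell\ge2$ was used only for the operator \eqref{Fdef}. The rest of the argument needs only $0<\ell<d-2$, and it applies without change.
\end{proof}

\end{document}
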